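\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem{Problem}{Problem}
\newtheorem{Maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\un}{\mathrm{un}}
\DeclareMathOperator{\Ann}{Ann}
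\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Uni}{Uni}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[The smallest big Cohen-Macaulay algebra]{The smallest big Cohen-Macaulay algebra and Roberts' question in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Almost Cohen-Macaulay algebra, big Cohen-Macaulay algebra, solid algebra, unipotent fundamental group}

\begin{abstract}
We prove that every big Cohen-Macaulay algebra over a normal isolated complex singularity of dimension at least three contains the ring of functions on a torsor under the unipotent fundamental group of the exceptional divisor. For three-dimensional Du Bois singularities this ring is itself big Cohen-Macaulay, so a smallest big Cohen-Macaulay algebra exists. Its transcendence degree can be any non-negative integer or infinite. It follows that the theorems of Hochster-Huneke and Bhatt on absolute integral closures have no analogue in characteristic zero, even after adjoining finitely many transcendental elements. We also show that Roberts' question on almost Cohen-Macaulay integral extensions, in the form answered by Nakazato and Shimomoto in mixed characteristic, has a negative answer in equal characteristic zero.
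\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All rings are commutative and unital. Let $R$ be a complete Noetherian local domain with absolute integral closure $R^+$. In prime characteristic, $R^+$ is a big Cohen-Macaulay algebra by a theorem of Hochster and Huneke \cite{HH92}. In mixed characteristic, following work of Heitmann \cite{He02} and Andr\'e \cite{An18}, Nakazato and Shimomoto \cite{NS} found an almost Cohen-Macaulay normal domain inside $R^+$. Bhatt \cite{Bh20} proved that a system of parameters beginning with $p$ is even regular on $R^+$. The paper \cite{NS} is motivated by the following question, which it poses in all characteristics.

\begin{question}[Roberts]\label{Q1}
Is some ring between $R$ and $R^+$ an almost Cohen-Macaulay $R$-algebra?
\end{question}

The case left over is equal characteristic zero. There big Cohen-Macaulay algebras exist \cite{HH95}, \cite{Sc04}, but the trace map shows that none is integral over $R$ when $R$ is normal and not Cohen-Macaulay. The constructions just cited adjoin infinitely many transcendental elements. Since the purpose of Question \ref{Q1} is to find small Cohen-Macaulay algebras, we also ask the following.

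\begin{question}\label{Q2}
How many transcendental elements does a big Cohen-Macaulay $R$-algebra need? Do finitely many always suffice?
\end{question}

\subsection{Main results on commutative algebra}

For a reduced connected projective scheme $Z$, let $\pi^{\un}(Z)$ be the Tannaka group of the vector bundles on $Z$ that are iterated extensions of $\cO_Z$. Our first result ties Question \ref{Q2} to this group; see Theorems \ref{embed} and \ref{DuBois}.

\begin{Maintheorem}\label{MT1}
Let $R$ be a complete normal local $\CC$-algebra of dimension $d\ge3$, with residue field $\CC$ and an isolated singularity. Let $Y\to\Spec R$ be a log resolution obtained by blowing up an $\fm$-primary ideal, and let $Z$ be the reduced exceptional divisor. Then there is a $\pi^{\un}(Z)$-torsor over $Y$ whose ring of functions $R^{\un}$ has the following properties.
\begin{enumerate}
\item $R^{\un}$ is a domain of transcendence degree $\dim\pi^{\un}(Z)$ over $R$.
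\item $R^{\un}$ embeds in every big Cohen-Macaulay $R$-algebra $B$. In particular,
$$\trdeg_RB\ \ge\ \dim\pi^{\un}(Z)\ \ge\ \tfrac12\, b_1(Z).$$
\item If $d=3$ and $R$ is Du Bois, then $R^{\un}$ is a balanced big Cohen-Macaulay $R$-algebra.
\end{enumerate}
\end{Maintheorem}

Thus a three-dimensional isolated Du Bois singularity, for instance a log canonical one \cite{KK10}, has a big Cohen-Macaulay algebra that is contained in all the others. The group $\pi^{\un}(Z)$ is often infinite-dimensional, and the second half of Question \ref{Q2} has a negative answer; see \S\ref{SecInf}.

\begin{Maintheorem}\label{MT2}
The following assertions hold.
\begin{enumerate}
\item Let $C$ be a smooth projective complex curve of genus at least $2$ and let $d\ge3$. Every big Cohen-Macaulay algebra over a completed section ring of $C\times\PP^{d-2}$ has infinite transcendence degree.
\item Let $R\supset\QQ$ be any complete Noetherian local domain of dimension at least $3$. Every $R^+$-algebra that is big Cohen-Macaulay over $R$ has infinite transcendence degree over $R$.
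\item For each prime $p$ there is a complete normal local domain of mixed characteristic $(0,p)$ and dimension $4$ all of whose balanced big Cohen-Macaulay algebras have infinite transcendence degree.
\item For each integer $n\ge0$ there is a three-dimensional $R$ as in Main Theorem \ref{MT1} for which the least transcendence degree of a big Cohen-Macaulay algebra is $n$.
\end{enumerate}
\end{Maintheorem}

We then answer Question \ref{Q1}; see \S\ref{SecRob}. Almost ring theory is taken with respect to an idempotent ideal $I$. In \cite{NS}, as in \cite{GR03}, the module $I\otimes I$ is assumed to be flat. Part (2) below shows that dropping this assumption does not help if one wants a normal algebra, such as the one constructed in \cite{NS}.

\begin{Maintheorem}\label{MT3}
Let $R\supset\QQ$ be a complete normal local domain and let $R\subset T\subset R^+$. Suppose that $T$ is $I$-almost Cohen-Macaulay for an idempotent ideal $I\subset T$.
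\begin{enumerate}
\item If $I\otimes_TI$ is flat, then $R$ is Cohen-Macaulay.
\item If $\dim R=3$ and $T$ is normal, then $R$ has a lim Cohen-Macaulay sequence.
\end{enumerate}
Consequently, there is a three-dimensional normal isolated singularity over $\CC$ with no normal integral extension that is almost Cohen-Macaulay for any idempotent ideal.
\end{Maintheorem}

The last sentence uses a theorem from a recent preprint of Anghel and Chindea \cite{AC2}, recalled as Theorem \ref{ACthm}. Nothing else in this paper depends on it.

\subsection{Main result on unipotent torsors}

A map from $R^{\un}$ to a big Cohen-Macaulay algebra exists for formal reasons, as in Hochster's theory of algebra modifications. The difficulty is to prove that it is injective. We deduce this from the following statement; see Theorem \ref{rigid}.

\begin{Maintheorem}\label{MT4}
Let $R$, $Y$ and $Z$ be as in Main Theorem \ref{MT1}. Let $P\to Y$ be a torsor under a unipotent algebraic group, and suppose that every regular function on $P|_Z$ is constant. Then the kernel of a nonzero $R$-linear map $\Gamma(P,\cO_P)\to R$ contains no nonzero ideal.
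\end{Maintheorem}

In other words, $\Gamma(P,\cO_P)$ has no proper quotient that is solid in the sense of Hochster \cite{Ho94}. The proof has three steps.
\begin{enumerate}
\item[$\bullet$] Take leading terms of linear functionals along each component of $Z$.
\item[$\bullet$] Use the semistability of tensor products to show that the support of a leading term is stable under monodromy.
\item[$\bullet$] Use elementary modifications to show that these supports match along the double locus of $Z$.
\end{enumerate}

Minimal solid algebras and minimal seeds were studied by Hochster \cite{Ho94} and Dietz \cite{Di07}. The idea of testing the solidity of a torsor by slopes comes from Brenner's work on graded rings of dimension two \cite{Br04}. Roberts, Singh and Srinivas \cite{RSS07} used the Albanese map to study the classes in $H^1(Z,\cO_Z)$ for cones; these classes account for the abelian quotient of $\pi^{\un}(Z)$. Bhatt \cite{Bh14} found cohomological obstructions to module-finite Cohen-Macaulay algebras in positive characteristic. We are not aware of earlier lower bounds, beyond the trace obstruction, for the transcendence degree of big Cohen-Macaulay algebras.

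In \S\ref{SecNot} we fix notation. In \S\ref{SecPre} we prove three lemmas on unipotent bundles. Main Theorem \ref{MT4} is proved in \S\ref{SecRig}, and the other main theorems in \S\ref{SecApp}.

\textbf{Caution}: In \cite{RSS07} a module is called almost zero when each of its elements is killed by elements of arbitrarily small valuation. This is weaker than being killed by one idempotent ideal, and we prove nothing about that form of Roberts' question. Main Theorem \ref{MT3} also leaves open the case in which $T$ is not normal and $I\otimes I$ is not flat.

\section{Notation and conventions}\label{SecNot}

\subsection{Cohen-Macaulay algebras}
Let $(R,\fm)$ be a Noetherian local domain of dimension $d$ with fraction field $K$. An $R$-algebra $B$ is \textit{big Cohen-Macaulay} if $\fm B\ne B$ and some system of parameters is a regular sequence on $B$. It is \textit{balanced} if this holds for every system of parameters. A big Cohen-Macaulay algebra satisfies $H^i_\fm(B)=0$ for $i<d$ and $H^d_\fm(B)\neq0$.

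An $R$-algebra $B$ is \textit{solid} if there is an $R$-linear map $\phi:B\to R$ with $\phi(1)\ne0$. For complete $R$ this is equivalent to $H^d_\fm(B)\ne0$ \cite[Corollary 2.4]{Ho94}.

We write $\trdeg_RB$ for the supremum of the sizes of finite subsets of $B$ that are algebraically independent over $R$. By Noether normalization, it is the supremum of the dimensions of the finitely generated $K$-subalgebras of $B\otimes_RK$. It is therefore unchanged by base change along an injection of domains.

Let $T$ be an $R$-algebra with an ideal $I=I^2$. We call $T$ \textit{$I$-almost Cohen-Macaulay} if $I\cdot(T/\fm T)\ne0$ and, for some system of parameters $x_1,\dots,x_d$, the ideal $I$ kills the kernel of $x_{j+1}$ on $T/(x_1,\dots,x_j)$ for $0\le j<d$. The modules killed by $I$ form a Serre subcategory closed under direct limits. So the usual induction on the length of a regular sequence gives
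\begin{equation}\label{almostvan}
I\neq0\qquad\text{and}\qquad I\cdot H^i_\fm(T)=0\quad\text{for } i<d.
\end{equation}

\subsection{Unipotent bundles}
From now on $k$ is an algebraically closed field of characteristic zero, unless stated otherwise. A vector bundle is \textit{unipotent} if it has a flag of subbundles whose successive quotients are trivial line bundles.

Let $W$ be a reduced connected projective $k$-scheme. Its unipotent bundles form a neutral Tannakian category $\Uni(W)$ \cite[Chapter IV]{No82}. In particular, a morphism in $\Uni(W)$ has constant rank, and intersections of subobjects commute with passing to fibres. The Tannaka group at a chosen base point is a pro-unipotent group $\pi^{\un}(W)$. The regular representation of $\pi^{\un}(W)$ corresponds to a sheaf of algebras $\cA_W^{\un}$, which is a direct limit of unipotent bundles. The category $\Uni(W)$ is closed under extensions and the regular representation is injective, so
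\begin{equation}\label{univ}
H^0(W,\cA_W^{\un})=k,\qquad H^1(W,\cA_W^{\un})=0.
\end{equation}
By the Hochschild-Serre sequence, $H^1(\pi^{\un}(W),k)=H^1(W,\cO_W)$ and $H^2(\pi^{\un}(W),k)\subset H^2(W,\cO_W)$. Thus $\pi^{\un}(W)$ is topologically finitely generated. It is the limit of a finite or infinite tower $1=G_0\leftarrow G_1\leftarrow\cdots$ of central extensions by $\Ga$.

Let $G$ be a unipotent algebraic group, and let $\cA$ be the sheaf of functions on a $G$-torsor over a $k$-scheme. Choose a finite-dimensional $G$-stable subspace $V\subset k[G]$ that contains $1$ and generates $k[G]$. Its powers $V^n$ give unipotent subbundles $\cA_n\subset\cA$ with $\cA_n=(\cA_1)^n$ and $\cA=\bigcup_n\cA_n$. We use this notation throughout. Recall that $G$-torsors over affine schemes are trivial.

\subsection{Resolutions}
\begin{definition}\label{setting}
A \textit{resolved singularity} over $k$ consists of the following data.
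\begin{enumerate}
\item A normal Noetherian local $k$-algebra $(R,\fm)$ of dimension $d\ge2$ with residue field $k$.
\item The blow-up $Y\to\Spec R$ of an $\fm$-primary ideal, such that $Y$ is regular and the reduced closed fibre $Z=\bigcup E_i$ is a simple normal crossing divisor.
\end{enumerate}
A \textit{lifting} is an exact $k$-linear tensor functor $\lambda$ from $\Uni(Z)$ to vector bundles on $Y$, together with a tensor isomorphism $\lambda(\cV)|_Z\cong\cV$. Given a lifting, we put
$$R^{\un}:=\Gamma\big(Y,\lambda(\cA_Z^{\un})\big).$$
\end{definition}

We write $U=Y\setminus Z$ for the punctured spectrum. The divisor $Z$ is connected because $R$ is normal. There is a divisor $F=\sum a_iE_i$ with all $a_i>0$ such that $-F$ is ample. By Hironaka's theorem, every ring as in Main Theorem \ref{MT1} underlies a resolved singularity.

\begin{example}\label{cone}
Let $X$ be a smooth connected projective variety of positive dimension with an ample line bundle $L$. Let $R$ be the completion of $\bigoplus_{j\ge0}H^0(X,L^j)$ at its vertex. The total space of $L^{-1}$, base changed to $R$, is a resolution $Y$ with $Z=X$. Pullback along $Y\to X$ is a lifting.
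\end{example}

\section{Preliminary lemmas}\label{SecPre}

\subsection{Sections and subsheaves of unipotent bundles}

\begin{lemma}\label{nopoles}
For a resolved singularity and a unipotent bundle $\cV$ on $Y$, we have $\Gamma(Y,\cV)=\Gamma(U,\cV)$.
\end{lemma}

\begin{proof}
Suppose that $s\in\Gamma(U,\cV)$ has a nonzero divisor of poles $D=\sum d_iE_i$. Choose $i$ for which $t=d_i/a_i$ is largest, so that $t>0$. Then $s$ gives a nonzero section of $\cV(D)|_{E_i}$. As $\cV$ is unipotent, $\cO(D)|_{E_i}$ has a nonzero section. But $D=tF-D'$, where $D'$ is effective and does not contain $E_i$. So $D|_{E_i}$ has negative degree with respect to any ample class, a contradiction.
\end{proof}

On a smooth projective variety, degrees and slopes $\mu$ are taken with respect to a fixed ample divisor.

\begin{lemma}\label{degzero}
Let $E$ be a smooth connected projective variety and $\cV\in\Uni(E)$. A saturated subsheaf $\mathcal P\subset\cV$ with $\deg\mathcal P\ge0$ is a unipotent subbundle.
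\end{lemma}

\begin{proof}
We may assume $\mathcal P\ne0$. Intersect $\mathcal P$ with a flag $(\cV_t)$ of $\cV$. The successive quotients are ideal sheaves, so each nonzero one has degree $0$ and equals $\cO_E$ outside codimension $2$. The first nonzero $\mathcal P\cap\cV_t$ is saturated in $\cV_t$, hence reflexive. It therefore maps isomorphically onto $\cV_t/\cV_{t-1}=\cO_E$. Divide $\mathcal P$ and $\cV$ by this trivial subbundle and use induction on the rank.
\end{proof}

\subsection{Existence of a lifting}
The flat connection used below is the unipotent case of Simpson's correspondence \cite[\S3]{Si92}. We include its construction.

\begin{lemma}\label{lift}
A resolved singularity over $\CC$ with $R$ complete has a lifting.
\end{lemma}

\begin{proof}
Let $E$ be a smooth connected projective variety, and let $\Lambda^\bullet$ be its algebra of antiholomorphic forms. These forms are closed. By Hodge theory, the inclusion of $(\Lambda^\bullet,0)$ in the Dolbeault complex $(A^{0,\bullet},\bar\partial)$ is a quasi-isomorphism.

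Consider pairs $(V,\theta)$, where $V$ is a finite-dimensional vector space and $\theta\in\Lambda^1\otimes\operatorname{End}V$ is strictly triangular in some basis, with $\theta\wedge\theta=0$. Such a pair defines the unipotent bundle $(V\otimes C^\infty_E,\bar\partial+\theta)$. By induction on $\dim V$, the inclusion
$$(\Lambda^\bullet\otimes V,\theta\wedge)\longrightarrow(A^{0,\bullet}\otimes V,\bar\partial+\theta)$$
is a quasi-isomorphism. In degree $0$ this shows that the functor from pairs to $\Uni(E)$ is fully faithful. In degree $1$ it shows that the essential image is closed under extensions, so the functor is an equivalence. Hence $d+\theta$ equips every unipotent bundle on $E$ with a flat holomorphic connection. This connection is compatible with morphisms, with tensor products, and with restriction to smooth subvarieties.

For $\cV\in\Uni(Z)$, let $\mathbb V\subset\cV^{\mathrm{an}}$ be the sheaf of sections that are flat on every $E_i$. A vector in the fibre at $z\in Z$ extends uniquely to a local flat section on each $E_i$ through $z$. These sections agree on the double intersections, so they glue. Thus $\mathbb V$ is a local system and $\mathbb V\otimes\cO_Z^{\mathrm{an}}=\cV^{\mathrm{an}}$.

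The thickenings $nZ$ are projective over $\CC$ and have the same underlying space as $Z$. By GAGA and Grothendieck's existence theorem, the bundles $\mathbb V\otimes\cO_{nZ}^{\mathrm{an}}$ come from a vector bundle $\lambda(\cV)$ on $Y$. The construction is exact and respects tensor products.
\end{proof}

\section{A rigidity theorem for unipotent torsors}\label{SecRig}

\subsection{Functionals over a projective variety}

\textbf{Notation}: Let $E$ be a smooth connected projective variety of positive dimension with generic point $\xi$. Let $\cA$ be the sheaf of functions on a torsor over $E$ under a unipotent algebraic group $G$. We identify an ideal of the polynomial ring $\cA_\xi$ with the saturated ideal sheaf that it defines. Such an ideal is \textit{horizontal} if its intersection with every $\cA_n$ is a unipotent subbundle. For a line bundle $M$ and an $\cO_E$-linear map $\psi:\cA\to M$, put
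$$\Ann\psi:=\{a\in\cA_\xi\mid\psi(a\cA_\xi)=0\}.$$

\begin{proposition}\label{support}
Let $\psi:\cA\to M$ be nonzero and let $\fp$ be a minimal prime of $\Ann\psi$.
\begin{enumerate}
\item The ideal $\fp$ is horizontal.
\item Let $\Delta\subset E$ be a prime divisor with generic point $\delta$ and uniformizer $u$, and let $h\in\cA_\delta$. Suppose that for every $b>0$ there is an $N$ with $\psi(h^N\cA_\delta)\subset u^bM_\delta$. Then $h\in\fp_\delta+u\cA_\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\fp$ is an associated prime, $\fp=(\Ann\psi:g)$ for some $g\in\cA_\xi$. Choose a divisor $D$ with $g\in\Gamma(E,\cA(D))$, and put $M'=M(D)$. The map $\psi'=\psi(g\,\cdot\,):\cA\to M'$ has annihilator $\fp$. Let $\cQ=\cA/\fp$, a torsion-free sheaf of domains, and let $\cQ_n$ be the image of $\cA_n$ in it. We first prove the following bound.
\begin{enumerate}
\item[$(*)$] If $\cS\ne0$ is a coherent subsheaf of the constant sheaf $\cQ_\xi$ and $\psi'(\cS\cA)\subset M'$, then $\mu(\cS)\le\deg M'$.
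\end{enumerate}
Suppose not. Passing to the maximal destabilizing subsheaf, we may assume that $\cS$ is semistable with $\mu(\cS)>\deg M'$. The sheaf $\cS\otimes\cA_n$ is an iterated extension of copies of $\cS$, so it has no nonzero map to $M'$. Hence $\psi'(\cS\cA)=0$. As $\Ann\psi'=\fp$, this forces $\cS=0$, and $(*)$ follows.

(1): Suppose that $\deg\cQ_n>0$ for some $n$. Then $\cQ_n$ has a semistable subsheaf $\cS$ of positive slope. In characteristic zero, $\cS^{\otimes N}$ modulo torsion is semistable of slope $N\mu(\cS)$ \cite[Theorem 3.1.4]{HL10}. Its image $\cS^N\subset\cQ$ is nonzero because $\cQ$ is a sheaf of domains. So $\mu(\cS^N)\ge N\mu(\cS)$, which contradicts $(*)$ for large $N$. Therefore $\deg(\fp\cap\cA_n)\ge0$ for all $n$, and Lemma \ref{degzero} applies.

(2): The torsor corresponds to a homomorphism $\pi^{\un}(E)\to G$, and it is induced from a torsor under the image $H$. By (1), $\fp$ corresponds to an $H$-stable ideal of $k[G]$. Let $Q$ be the quotient of $k[G]$ by that ideal. The $H$-torsor is trivial on affine open sets, so $\cQ$ is locally isomorphic to $\cO_E\otimes_kQ$ as a filtered algebra. Hence $Q$ is a domain. Since $k$ is algebraically closed, so is $\cQ_\delta/u\cQ_\delta=k(\Delta)\otimes_kQ$. Moreover, $r_n:=\rk\cQ_n$ is a nonzero polynomial in $n$ for large $n$.

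Suppose that $h\notin\fp_\delta+u\cA_\delta$. Then $h$ is a nonzerodivisor on $\cQ_\delta/u\cQ_\delta$. Fix $b$ with $b\deg\Delta>\deg M'$. Choose $N$ as in the hypothesis, and choose $m$ with $h^N\in(\cA_m)_\delta$. Then $\psi'(h^N\cA_\delta)\subset u^bM'_\delta$. Let $\cS_n\subset\cQ_{n+m}(b\Delta)$ be the subsheaf of sections whose germ at $\delta$ lies in
$$(\cQ_{n+m})_\delta+u^{-b}h^N(\cQ_n)_\delta .$$
The inclusion $\psi'(\cS_n\cA)\subset M'$ holds at every point of codimension one, and hence everywhere.

Multiplication by $h^N$ is injective modulo $u$, so $h^N(\cQ_n)_\delta$ is a direct summand of rank $r_n$ in $(\cQ_{n+m})_\delta$. By (1) we have $\deg\cQ_{n+m}=0$. Thus
$$\mu(\cS_n)=\frac{r_n}{r_{n+m}}\,b\deg\Delta\ \longrightarrow\ b\deg\Delta\qquad(n\to\infty).$$
This contradicts $(*)$.
\end{proof}

\subsection{Functionals over a resolution}

We now prove Main Theorem \ref{MT4}, in a slightly more general form.

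\begin{theorem}[Rigidity of unipotent torsors]\label{rigid}
Fix a resolved singularity. Let $\cA$ be the sheaf of functions on a torsor over $Y$ under a unipotent algebraic group, and suppose that $H^0(Z,\cA|_Z)=k$. Put $A=\Gamma(Y,\cA)$. If $\phi:A\to R$ is a nonzero $R$-linear map, then $\ker\phi$ contains no nonzero ideal of $A$.
\end{theorem}

\begin{proof}
By Lemma \ref{nopoles}, $A=\Gamma(U,\cA)$. Since $U$ is quasi-affine, $\cA|_U$ is the sheaf associated with $A$, and $A_K:=A\otimes_RK$ is the generic stalk of $\cA$. Suppose that $\phi(fA)=0$ for some $0\ne f\in A$. Let $\Phi$ be the set of nonzero functionals
$$\phi(a\,\cdot\,):A_K\to K,\qquad a\in A_K .$$
Every member of $\Phi$ vanishes on $fA_K$.

\textit{Step 1: leading terms.} Let $\psi\in\Phi$. For some $0\neq r\in R$, the functional $r\psi$ maps $\cA|_U$ to $\cO_U$. Lemma \ref{nopoles}, applied to each $\cA_n^\vee$, shows that $r\psi$ maps $\cA$ to $\cO_Y$. So $\psi(\cA)$ is a nonzero coherent fractional ideal. Write $\cO_Y(-D_\psi)$ for its reflexive hull. For every $i$, restriction gives a nonzero map
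$$\psi_i:\cA|_{E_i}\longrightarrow\cO_Y(-D_\psi)|_{E_i}.$$

Let $\cI_i\subset\cA|_{E_i}$ be the intersection of all minimal primes of all the ideals $\Ann\psi_i$ with $\psi\in\Phi$. This is a proper ideal. It is horizontal by Proposition \ref{support} (1), since inside each $\cA_n|_{E_i}$ the intersection reduces to a finite one. It is also nonzero. Indeed, divide $f$ by the largest possible power of a uniformizer at the generic point of $E_i$. The result restricts to a nonzero element that lies in every $\Ann\psi_i$.

\textit{Step 2: the ideals agree on the double locus.} Let $\Delta$ be a component of $E_i\cap E_j$ with $i\ne j$. Let $\delta$ be its generic point, and let $u\in\cO_{Y,\delta}$ be an equation of $E_j$. Then $u$ restricts to a uniformizer of $\cO_{E_i,\delta}$. Take $h\in\cA_\delta\subset A_K$ whose restriction to $E_j$ lies in $\cI_j$.

For any $\chi\in\Phi$, some power $h^N$ restricts to an element of $\Ann\chi_j$. So $\chi'=\chi(h^N\,\cdot\,)$ is either zero, or a member of $\Phi$ such that $E_j$ has a larger coefficient in $D_{\chi'}$ than in $D_\chi$. Fix $\psi\in\Phi$ and repeat this argument. We find that for every $b>0$ there is an $N$ with
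$$\psi(h^N\cA_\delta)\subset u^b\,\cO_Y(-D_\psi)_\delta .$$

Restrict this inclusion to $E_i$ and apply Proposition \ref{support} (2). It shows that the value $h(\delta)$ lies in the fibre at $\delta$ of every minimal prime of $\Ann\psi_i$. Intersections of unipotent subbundles commute with fibres, so $h(\delta)\in\cI_i(\delta)$. Hence $\cI_j(\delta)\subset\cI_i(\delta)$, and by symmetry equality holds. Two subbundles of $\cA_n|_\Delta$ with the same generic fibre are equal. Therefore $\cI_i|_\Delta=\cI_j|_\Delta$.

\textit{Step 3: a nonconstant section.} Choose $n$ such that $\cI_i$ meets $\cA_n|_{E_i}$ nontrivially for every $i$. Choose a flag $(\cV_t)$ of $\cA_n|_Z$, with trivializations $\cV_t/\cV_{t-1}=\cO_Z$. The rank of $\cI_i\cap\cV_t|_{E_i}$ can be computed in any fibre. By Step 2 and the connectedness of $Z$, it does not depend on $i$.

Let $t$ be the least index for which this rank is positive. Then $\cI_i\cap\cV_t|_{E_i}$ maps isomorphically onto $\cO_{E_i}$. Let $s_i$ be the section that maps to $1$. By Step 2, $s_i$ and $s_j$ agree on $E_i\cap E_j$. As $Z$ has simple normal crossings, the $s_i$ glue to a nonzero section of $\cA|_Z$. By hypothesis this section is a constant, so $1\in\cI_i$. This contradicts Step 1.
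\end{proof}

\section{Applications of the rigidity theorem and Roberts' question}\label{SecApp}

\subsection{The smallest big Cohen-Macaulay algebra}

\begin{theorem}\label{embed}
Fix a resolved singularity with a lifting.
\begin{enumerate}
\item $R^{\un}$ is a domain, and $R^{\un}\otimes_RK$ is a polynomial ring over $K$ in $\dim\pi^{\un}(Z)$ variables.
\item Let $B$ be a solid $R$-algebra with $H^i_\fm(B)=0$ for $i\le2$. Then there is an $R$-algebra map $R^{\un}\to B$, and every such map is injective.
\end{enumerate}
In particular, if $R$ is complete and $d\ge3$, then $R^{\un}$ embeds in every big Cohen-Macaulay $R$-algebra.
\end{theorem}

\begin{proof}
Write $\pi^{\un}(Z)=\varprojlim G_n$ as in \S\ref{SecNot}. The restriction of $\lambda$ to the representations of $G_n$ defines a $G_n$-torsor $P_n\to Y$. Each $P_{n+1}\to P_n$ is a $\Ga$-torsor, and $R^{\un}=\bigcup_n\Gamma(P_n,\cO)$. By \eqref{univ}, all functions on $P_n|_Z$ are constant.

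(1): The ring $R^{\un}$ is torsion-free over $R$. Over $\Spec K$ the successive $\Ga$-torsors are trivial, and each adds one variable.

(2): Put $U_B=U\times_{\Spec R}\Spec B$. The hypothesis gives $\Gamma(U_B,\cO)=B$ and $H^1(U_B,\cO)=0$. So every $\Ga$-torsor over $U_B$ is trivial, and the map $U_B\to Y=P_0$ lifts successively to every $P_n$. Taking global functions gives a map $R^{\un}\to B$.

Now let $\alpha:R^{\un}\to B$ be any $R$-algebra map, and choose an $R$-linear map $\phi:B\to R$ with $\phi(1)\ne0$. The restriction of $\phi\circ\alpha$ to $\Gamma(P_n,\cO)$ is nonzero, and it vanishes on the ideal $\ker\alpha\cap\Gamma(P_n,\cO)$. By Theorem \ref{rigid}, this ideal is zero for every $n$.
\end{proof}

Recall that a normal isolated singularity is \textit{Du Bois} if and only if $H^i(Y,\cO_Y)\to H^i(Z,\cO_Z)$ is bijective for all $i>0$ \cite{St83}. We take this condition as the definition.

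\begin{theorem}\label{DuBois}
Fix a resolved singularity with a lifting, and suppose that $R$ is complete and Du Bois with $d\ge3$. If $H^i(Z,\cA^{\un}_Z)=0$ for $2\le i\le d-2$, then $R^{\un}$ is a balanced big Cohen-Macaulay $R$-algebra. In particular, this is always so when $d=3$.
\end{theorem}

\begin{proof}
Put $\cA=\lambda(\cA_Z^{\un})$. The Du Bois condition gives $H^i(Y,\cO_Y(-Z))=0$ for $i>0$. The Grauert-Riemenschneider theorem in its dual form gives $H^i_Z(Y,\cO_Y)=0$ for $i<d$; see \cite{Mu25} for this statement over complete local rings. Both vanishings persist after tensoring with $\cA$, which is a direct limit of unipotent bundles. With \eqref{univ} and the hypothesis, we obtain
$$H^i(U,\cA)\cong H^i(Y,\cA)\cong H^i(Z,\cA_Z^{\un})=0\qquad(1\le i\le d-2).$$

Let $x_1,\dots,x_d$ be a system of parameters, and put $\mathcal F_j=\cA|_U/(x_1,\dots,x_j)$. Since $U$ is regular and $\cA$ is flat, $x_{j+1}$ acts injectively on $\mathcal F_j$. Induction on $j$ gives $H^i(U,\mathcal F_j)=0$ for $0<i<d-1-j$. Also $R^{\un}=\Gamma(U,\mathcal F_0)$ by Lemma \ref{nopoles}. It follows that
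$$R^{\un}/(x_1,\dots,x_j)\longrightarrow\Gamma(U,\mathcal F_j)$$
is bijective for $j\le d-2$ and injective for $j=d-1$. Hence $x_{j+1}$ is a nonzerodivisor on its source for each $j<d$.

Finally, restriction to $Z$ is a ring map $R^{\un}\to H^0(Z,\cA_Z^{\un})=k$ that kills $\fm$. So $\fm R^{\un}\ne R^{\un}$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{MT1}]
Apply Lemma \ref{lift} and Theorems \ref{embed} and \ref{DuBois}. It remains to prove the last inequality in (2). The abelianization of $\pi^{\un}(Z)$ has dimension $h^1(Z,\cO_Z)$. The mixed Hodge structure on $H^1(Z,\CC)$ has types $(0,0)$, $(0,1)$ and $(1,0)$, and its quotient by $F^1$ is $H^1(Z,\cO_Z)$. Hence $2h^1(Z,\cO_Z)\ge b_1(Z)$.
\end{proof}

\subsection{Rings that need infinitely many transcendental elements}\label{SecInf}

A minimal presentation of the Lie algebra of $\pi^{\un}(Z)$ has $h^1(Z,\cO_Z)$ generators and at most $h^2(Z,\cO_Z)$ relations. By the Golod-Shafarevich inequality \cite{Ko77}, a pro-nilpotent Lie algebra minimally presented by $g\ge2$ generators and fewer than $g^2/4$ relations is infinite-dimensional. This gives a numerical criterion.

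\begin{corollary}\label{GS}
Let $R$ and $Z$ be as in Main Theorem \ref{MT1}. If $h^1(Z,\cO_Z)\ge2$ and $4h^2(Z,\cO_Z)<h^1(Z,\cO_Z)^2$, then every big Cohen-Macaulay $R$-algebra has infinite transcendence degree.
\end{corollary}

For Main Theorem \ref{MT2} we need a version over other fields.

\begin{lemma}\label{transfer}
Let $k_0$ be a field of characteristic zero, and let $C$ be a smooth, projective, geometrically connected curve over $k_0$ of genus $g\ge2$. Let $(R,\fm)$ be a Noetherian local domain whose completion is a completed section ring of $C\times\PP^e$ with $e\ge1$. If $B$ is a solid $R$-algebra with $H^i_\fm(B)=0$ for $i\le2$, then $\trdeg_RB=\infty$.
\end{lemma}

\begin{proof}
Let $k$ be an algebraic closure of $k_0$, and let $R'$ be the corresponding completed section ring of $X=C_k\times\PP^e_k$. The map $R\to R'$ is flat, and $\fm R'$ is the maximal ideal. So $B\otimes_RR'$ satisfies the same hypotheses over $R'$, and it has the same transcendence degree. Since $h^1(X,\cO_X)=g$ and $h^2(X,\cO_X)=0$, the group $\pi^{\un}(X)$ is free pro-unipotent on $g\geq 2$ generators. It is therefore infinite-dimensional. Now apply Example \ref{cone} and Theorem \ref{embed}.
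\end{proof}

\begin{proof}[Proof of Main Theorem \ref{MT2}]
(1): This is a special case of Lemma \ref{transfer}.

(2): Choose a module-finite extension $A=k_0[[x_1,\dots,x_d]]\subset R$. Let $R_1$ be a completed section ring of $C\times\PP^{d-2}$ over $k_0$, with $C$ of genus $2$. It is also a module-finite domain extension of $A$, so it embeds in $A^+=R^+$.

Let $B$ be an $R^+$-algebra that is big Cohen-Macaulay over $R$. Its local cohomology with support in $(x_1,\dots,x_d)$ is nonzero in degree $d$ and zero in lower degrees. So $B$ is solid over $R_1$, and Lemma \ref{transfer} gives $\trdeg_{R_1}B=\infty$. Elements that are algebraically independent over $R_1$ are so over $A$. They are then independent over $R$, since a nonzero ideal of the domain $R[z_1,\dots,z_n]$ meets $A[z_1,\dots,z_n]$ nontrivially.

(3): Let $\mathcal C$ be a smooth projective curve of genus $2$ over $\mathbb Z_p$. Let $S$ be the section ring of an ample line bundle on $\mathcal C\times\PP^1$, and let $R$ be its completion at $(p)+S_+$. This is a normal domain of dimension $4$. The prime $\fp=S_+R$ has height $3$, and $R/\fp^n=S/S_+^n$ for all $n$. So the completion of $R_\fp$ is the completed section ring of the generic fibre.

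Let $B$ be a balanced big Cohen-Macaulay $R$-algebra. It is solid, so $B_\fp$ is solid over $R_\fp$. The prime $\fp$ contains three members of a system of parameters, so $H^i_\fp(B)=0$ for $i\le2$. Lemma \ref{transfer} applies to $B_\fp$.

(4): We first find a smooth projective surface $X$ with $\pi^{\un}(X)=\Ga^n$. For an abelian variety $J$ of dimension $n$, the pairs $(V,\theta)$ in the proof of Lemma \ref{lift} are $n$-tuples of commuting nilpotent endomorphisms. So $\pi^{\un}(J)=\Ga^n$. For $n\le2$, take $X=J\times\PP^{2-n}$. For $n>2$, take a general complete intersection surface $X\subset J$ of very ample divisors. By Kodaira vanishing, $H^i(J,\cV)\to H^i(X,\cV)$ is bijective for $i\le1$ and all unipotent $\cV$. Hence restriction is an equivalence $\Uni(J)\to\Uni(X)$.

Choose an ample $L$ on $X$ with $H^i(X,L^j)=0$ for all $i,j>0$. The completed section ring is then Du Bois, and Main Theorem \ref{MT1} gives the assertion.
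\end{proof}

\subsection{Almost Cohen-Macaulay integral extensions}\label{SecRob}

In this subsection, $R\supset\QQ$ is a complete normal local domain and $R\subset T\subset R^+$. We fix an idempotent ideal $I\subset T$ satisfying \eqref{almostvan}. Since $T$ is a domain integral over $R$, we can also fix a nonzero element $g\in I\cap\fm$. For every $N$ we have $g\in I^N$. We write $\operatorname{tr}$ for the field trace divided by the degree. It is defined on any algebraic extension in characteristic zero.

\begin{proof}[Proof of Main Theorem \ref{MT3} (1)]
The flat module $I\otimes_TI$ is torsion-free of rank one and surjects onto $I$. So $I$ is flat. Choose $N>v_\fp(g)$ for all height one primes $\fp$ of $R$, where $v_\fp$ is the normalized valuation. Choose nonzero $a_1,\dots,a_m\in I$ with $g\in(a_1,\dots,a_m)^N$.

Apply the equational criterion of flatness to the relations $a_l\cdot a_j-a_j\cdot a_l=0$ in $I$. It gives $c_i\in I$ and $u_{ji}\in T$ with
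$$a_j=\sum_iu_{ji}c_i,\qquad a_lu_{ji}=a_ju_{li}.$$
The fraction $w_i=u_{ji}/a_j$ does not depend on $j$, and $\sum_iw_ic_i=1$.

Let $v$ be any extension of some $v_\fp$ to $\Frac(R^+)$. Then $v(a_j)\le v(g)/N<1$ for some $j$, so $v(w_i)>-1$. Hence $v_\fp(\operatorname{tr}(w_it))>-1$ for all $t\in T$ and all $\fp$. Since $R$ is normal, $\phi_i=\operatorname{tr}(w_i\,\cdot\,)$ maps $T$ into $R$. Now $\sum_i\phi_i(c_i)=1$, so the identity of $R$ is the sum of the composites
$$R\longrightarrow T\xrightarrow{\ c_i\ }T\xrightarrow{\ \phi_i\ }R.$$
By \eqref{almostvan}, each of them induces zero on $H^j_\fm(R)$ for $j<\dim R$. Thus $R$ is Cohen-Macaulay.
\end{proof}

Following Bhatt, Hochster and Ma \cite{BHM}, a sequence $(M_N)$ of finite $R$-modules of full dimension is \textit{lim Cohen-Macaulay} if, for some system of parameters, the lengths of the positive Koszul homology modules of $M_N$ are $o(\nu(M_N))$. Here $\nu$ is the minimal number of generators. The passage to a dual module in the next proof is in the spirit of the dualizing replacement of \cite{AC1}.

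\begin{proof}[Proof of Main Theorem \ref{MT3} (2)]
If $I=T$, then $R$ is Cohen-Macaulay by (1) and the constant sequence $R$ works. So assume $I\ne T$. Extend $g$ to a system of parameters $x,y,g$. Let $k_0$ be a coefficient field of $R$ and put $A=k_0[[x,y,g]]$. Lengths and multiplicities are computed over $k_0$.

Fix $N$. As $T$ is normal, there are a normal ring $S$, finite over $R$ and contained in $T$, and an ideal $I_0\subset I\cap S$ with $g\in I_0^N$. The normalized trace splits $S\to T$, so $I_0$ kills $H:=H^2_\fm(S)$. The module $H$ has finite length, because $S$ is Cohen-Macaulay on its punctured spectrum. Put $r=\rk_AS$, so that $r=e(x,y,g;S)$.

Let $\fq$ range over the minimal primes of $(x,y)S$. Let $v_\fq$ be the valuation of the normalization of the complete one-dimensional domain $S/\fq$. A general $\QQ$-linear combination $c$ of generators of $I_0$ satisfies $v_\fq(c)=v_\fq(I_0)\le v_\fq(g)/N$ for every $\fq$. By the associativity formula, $e(x,y,z;S)=\sum_\fq n_\fq v_\fq(z)$ for every parameter $z$ on $S/(x,y)$, with positive integers $n_\fq$ that do not depend on $z$. Hence
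$$e(x,y;S/cS)=e(x,y,c;S)\le r/N.$$

Since $S$ has depth at least $2$ and $cH=0$, we have $H^0_\fm(S/cS)=0$ and $H^1_\fm(S/cS)=H$. Let $S'$ be the module of sections of $S/cS$ on the punctured spectrum. Then there is an exact sequence
$$0\to S/cS\to S'\to H\to0,$$
and $S'$ is a finite Cohen-Macaulay module of dimension $2$. Therefore
\begin{equation}\label{gens}
\dim_{k_0}H/(x,y)H\ \le\ \dim_{k_0}S'/(x,y)S'=e(x,y;S/cS)\ \le\ r/N.
\end{equation}

Put $M_N=\Hom_A(S,A)$, a finite $R$-module. The $A$-module $S$ has projective dimension at most $1$. Dualizing a free resolution and using local duality gives an exact sequence of $A$-modules
$$0\to M_N\to A^b\to A^a\to H^\vee\to0 .$$
So for $i\ge1$ we have
$$H_i(x,y,g;M_N)=\Tor_i^A(M_N,k_0)=\Tor^A_{i+2}(H^\vee,k_0).$$
This vanishes for $i\ge2$. For $i=1$ it is the socle of $H^\vee$, which is dual to $H/(x,y,g)H$ and has dimension at most $r/N$ by \eqref{gens}. On the other hand, $\nu(M_N)\ge r/\rk_AR$. Thus $(M_N)$ is lim Cohen-Macaulay.
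\end{proof}

The final assertion of Main Theorem \ref{MT3} follows from part (2) and the next result.

\begin{theorem}[Anghel-Chindea {\cite[Theorem B]{AC2}}]\label{ACthm}
Let $X$ be a smooth connected complex projective surface, and let $L$ be an ample, globally generated divisor with $L^2<K_X^2-8\chi(\cO_X)$. Let $R$ be the completed section ring. Then there is an $\varepsilon>0$ such that
$$\sum_{i\ge1}(-1)^{i-1}\ell\big(H_i(\mathbf y;M)\big)\ge\varepsilon\,\nu(M)$$
for every finite $R$-module $M$ and every system of parameters $\mathbf y$. In particular, $R$ has no lim Cohen-Macaulay sequence.
\end{theorem}

Such pairs $(X,L)$ exist among the Hirzebruch-Kummer covers of the plane; see \cite[\S1]{AC1} and \cite[\S8]{AC2}.

\begin{example}
Flatness cannot be omitted from Main Theorem \ref{MT3} (1). We use the tower of isogenies from \cite{RSS07}. Let $R$ be the completed section ring of a symmetric, normally generated line bundle $L$ on an abelian surface $J$. Then $H^2_\fm(R)=H^1(J,\cO_J)$ is nonzero and is killed by $\fm$. The isomorphism $[2]^*L\cong L^4$ gives a finite endomorphism of $R$ that sends $\fm$ into $\fm^4$. The direct limit $T$ along this endomorphism is a normal integral extension of $R$. Its maximal ideal is idempotent and kills $H^i_\fm(T)$ for $i<3$.
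\end{example}

Main Theorem \ref{MT1} determines the least transcendence degree only under the hypotheses of Theorem \ref{DuBois}. We do not know the answer to the following.

\begin{Problem}
Let $R$ be as in Main Theorem \ref{MT1}, and suppose that $\pi^{\un}(Z)$ is finite-dimensional. Does $R$ have a big Cohen-Macaulay algebra of finite transcendence degree?
\end{Problem}

\end{document}
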